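\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[unicode]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\DeclareMathOperator{\dist}{dist}

\title{A retract of an automatic group which is not automatic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We exhibit an automatic group $G$ with a retract $W$ which is not automatic,
answering a question of Gersten. The group $W$ is an HNN extension of
$F_2\times F_2$ over four pairs of cyclic subgroups, and $G$ is the
corresponding extension of $F_2\times F_2\times\Z$. The group $G$ is also
CAT(0), whereas $W$ is not quasi-isometric to any automatic, CAT(0) or almost
convex group. Thus neither the automatic groups nor the CAT(0) groups are
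closed under retracts, even up to quasi-isometry.
\end{abstract}

\section{Introduction}

The class of automatic groups is closed under direct products, free products
and passage to subgroups and overgroups of finite index \cite{ECHLPT}. Gersten
asked whether it is also closed under retracts \cite[Problem (H10)]{BMS}. Here
a subgroup $W$ of $G$ is a \emph{retract} if some homomorphism $G\to W$
restricts to the identity on $W$. We answer this question in the negative,
using two groups built from $F_2\times F_2$. Let
\[P=F(a,b)\times F(c,d)\qquad\text{and}\qquad Q=P\times\langle z\rangle,\]
where $z$ has infinite order, and consider the elements
\[u_0=a,\quad u_1=(ac)^3,\quad u_2=(bc)^3,\quad u_3=(bd)^3,\quad u_4=(ad)^3.\]
Our two groups are the HNN extensions
\begin{align*}
W&=\langle P,t_1,t_2,t_3,t_4\mid t_j^{-1}u_0t_j=u_j\text{ for }1\le j\le4\rangle,\\
G&=\langle Q,t_1,t_2,t_3,t_4\mid t_j^{-1}u_0t_j=u_j\text{ for }1\le j\le4\rangle.
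\end{align*}
The natural map $W\to G$, followed by the map $G\to W$ which kills $z$, is the
identity, so $W$ is a retract of $G$. We prove that \emph{$G$ is automatic and
$W$ is not}. We also show that $G$ is CAT(0), and that no finitely generated
group quasi-isometric to $W$ has any of the following properties:
\begin{itemize}
\item being automatic,
\item acting properly and cocompactly by isometries on a CAT(0) space,
\item being almost convex with respect to some finite generating set.
\end{itemize}
Section \ref{sec:gauge} describes a consequence shared by these three
properties, and Section \ref{sec:W} shows that it fails in $W$. Section
\ref{sec:G} constructs an automatic structure for $G$.

The starting point is Elvey Price's Cayley graph for $F_2\times F_2$ which is
not minimally almost convex \cite{EP}. He changes the geometry by multiplying
the generators of one factor by a letter which commutes with them, and he then
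exploits the fact that the path $a^nb^{-n}$ has both ends in the subgroup
$\langle ac,bc\rangle$ but travels far from it. We use both of these ideas. In
$W$, the stable letters make $ac$, $bc$, $bd$ and $ad$ cheap compared with
$a$, whatever the generating set, and the peak of the path $a^nb^{-n}$ becomes
an obstruction to every automatic structure. In $G$ the peak can be levelled by
multiplying the generators by powers of $z$.

A retract of an automatic group inherits a finite presentation, a quadratic
isoperimetric inequality and a synchronous combing, so the usual tests for
non-automaticity do not apply to it. For instance, Bridson's combable groups
which are not automatic \cite{Bridson} are detected by their cubic Dehn
functions. In the positive direction, free factors of automatic groups are
automatic \cite{BGSS}, and Mosher proved that direct factors of biautomatic
groups are biautomatic \cite{Mosher}. Our example does not decide whether direct
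factors of automatic groups are automatic, and we do not know whether $G$ is
biautomatic.

Several other ingredients have precedents. Gersten used stable letters to impose
relations between translation lengths in \cite{Gersten}. The loops in Section
\ref{sec:W} are those which show that the Bestvina--Brady subgroup of
$F_2\times F_2$ is not finitely presented \cite{BB,DL}. The condition in Section
\ref{sec:gauge} is related to tame combings \cite{MT}, and especially to
Hermiller and Meier's description of almost convexity in those terms \cite{HM}.
Finally, Hermiller, Holt, Rees and Susse \cite{HHRS} build automatic structures
on graphs of groups by moving bounded elements of edge groups to the left. We
follow this plan, but keep the paths synchronised by a different method, in
place of their hypotheses on geodesics.

\section{Automatic structures and gauges}\label{sec:gauge}

Let $\Gamma$ be a group with a finite generating set $A$. We write $\dist$ for
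the word metric and $|g|=\dist(1,g)$. A starting vertex and a word over
$A^{\pm1}$ determine a path $p$ in the Cayley graph. We write $p(t)$ for the
vertex reached after $t$ letters, or for the final vertex if the word has fewer
than $t$ letters. We allow $1\in A$, and this letter is read as a pause of
length one.

Two paths $p,p'$ \emph{$K$-fellow travel} if $\dist(p(t),p'(t))\le K$ for all
$t\ge0$. We call them \emph{$K$-close} if, in addition, their lengths differ by
at most $K$. We will use the following observation about concatenations.
\begin{itemize}
\item[$(*)$] Suppose that for each $l$ the paths $p_l$ and $p'_l$ are $K$-close,
and the lengths of $p_1\cdots p_l$ and $p'_1\cdots p'_l$ differ by at most $K$.
Then $p=p_1\cdots p_n$ and $p'=p'_1\cdots p'_n$ are $2K$-close.
\end{itemize}
Indeed, each vertex $p(t)$ is within $K$ of a vertex $p'(t')$ with
$|t-t'|\le K$.

\begin{defn}
The group $\Gamma$ is \emph{automatic} if there are a finite generating set
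$A=A^{-1}$, a regular language $L\subseteq A^*$ which maps onto $\Gamma$, and a
constant $K$, such that any two paths from $1$ which are labelled by words of
$L$ and end at distance at most $1$ apart $K$-fellow travel.
\end{defn}

In an automatic group, $L$ can be chosen to contain exactly one word for each
element \cite[Theorem 2.5.1]{ECHLPT}. In that case the words for adjacent
elements have lengths differing by a bounded amount
\cite[Lemma 2.3.9]{ECHLPT}.

The next definition isolates the only feature of automatic groups that we will
use against $W$. For a loop $\ell$, we write $\max_\ell f$ for the largest value
of a function $f$ on the vertices of $\ell$.

\begin{defn}
A function $f:\Gamma\to\R$ is a \emph{gauge} if there is a constant $K\ge1$
such that:
\begin{itemize}
\item[(G1)] $|f(g)-f(h)|\le K\dist(g,h)$ for all $g,h\in\Gamma$.
\item[(G2)] $f(g)\ge |g|/K-K$ for all $g\in\Gamma$.
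\item[(G3)] Every loop $\ell$ in the Cayley graph is, as an integral $1$-chain,
a finite sum of loops of length at most $K$, each of which has a vertex $g$ with
$f(g)\le\max_\ell f+K$.
\end{itemize}
\end{defn}

\begin{lemma}\label{lem:qi}
Having a gauge is a quasi-isometry invariant of finitely generated groups. In
particular, it does not depend on the generating set.
\end{lemma}
\begin{proof}
Let $f$ be a gauge on $\Gamma$, and let $\phi:\Gamma'\to\Gamma$ be a
quasi-isometry with quasi-inverse $\psi$. Then $f\circ\phi$ satisfies (G1) and
(G2). Extend $\phi$ and $\psi$ to $1$-chains by sending each edge to a geodesic
between the images of its ends. These geodesics have bounded length.

Given a loop $\ell$ for $\Gamma'$, decompose $\phi(\ell)$ using (G3) and apply
$\psi$. This writes $\psi\phi(\ell)$ as a sum of loops of bounded length, each
having a vertex at which $f\circ\phi$ is at most $\max_\ell(f\circ\phi)$ plus a
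constant. By joining each vertex $g$ of $\ell$ to $\psi\phi(g)$, we write
$\ell-\psi\phi(\ell)$ as a sum of loops of bounded length which meet $\ell$.
Hence $f\circ\phi$ satisfies (G3).
\end{proof}

\begin{lemma}\label{lem:gauge}
If $\Gamma$ is automatic, CAT(0), or almost convex with respect to some finite
generating set, then $\Gamma$ has a gauge.
\end{lemma}
\begin{proof}
We begin with a criterion for (G3). Suppose that to each $g\in\Gamma$ we assign
a sequence $g_0,g_1,\ldots$ which starts at $1$ and is eventually equal to $g$.
Suppose also that, for some constant $C$,
\begin{equation}\label{eq:ladder}
\dist(g_t,g_{t+1})\le C,\qquad \dist(g_t,h_t)\le C,\qquad f(g_t)\le f(g)+C
\end{equation}
for all $t$ and all adjacent $g,h$. Join consecutive terms by geodesics to get a
path $p_g$ from $1$ to $g$. If $e$ is an edge from $g$ to $h$, then geodesics
from $g_t$ to $h_t$ cut the cycle $p_g+e-p_h$ into loops of bounded length, each
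containing some $g_t$. When we sum over the edges of a loop $\ell$, the paths
$p_g$ cancel, and (G3) follows.

Suppose that $\Gamma$ is automatic, and choose $L$ with one word for each
element. Let $f(g)$ be the length of the word for $g$, and let $g_t$ be the
vertices of its path. Then (G1), (G2) and the first two inequalities in
\eqref{eq:ladder} hold. Let $S$ be the number of states of an automaton accepting
$L$. If $t\le f(g)$, then the prefix of length $t$ of the word for $g$ can be
extended to a word of $L$ by adding at most $S$ letters. By (G1), this gives
$f(g_t)\le t+S+KS\le f(g)+S+KS$. If $t>f(g)$ then $g_t=g$. So the third
inequality holds too.

Suppose that $\Gamma$ acts properly and cocompactly on a CAT(0) space $X$. Fix
$o\in X$ and let $f(g)=\dist_X(o,go)$. The orbit map is a quasi-isometry, which
gives (G1) and (G2). For $0<t<f(g)$, choose $g_t$ so that $g_to$ is uniformly
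close to the point at distance $t$ along the geodesic from $o$ to $go$. Put
$g_0=1$, and $g_t=g$ for all remaining $t$. Then \eqref{eq:ladder} holds, the
middle inequality by convexity of the metric.

Finally, suppose that the Cayley graph is almost convex, and let $f(g)=|g|$. By
\cite{Cannon}, there is a constant $C$ such that any two elements of the same
length $r$, at distance at most $3$, are joined inside the ball of radius $r$ by
a path of length at most $C$. Let $\ell$ be a loop with $\max_\ell f=r\ge1$. Move
each vertex of length $r$ to a neighbour of length $r-1$. The ends of each
affected edge now have length $r-1$ and are at distance at most $3$, so we can
rejoin them by a short path in the ball of radius $r-1$. The new loop differs
from $\ell$ by a sum of loops of length at most $C+3$ in the ball of radius $r$.
Induction on $r$ gives (G3).
\end{proof}

\section{The group $W$ is not automatic}\label{sec:W}

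In this section we use the generators $a,b,c,d,t_1,\ldots,t_4$ for $W$. Define
the homomorphism $\chi:Q\to\Z$ by
\[\chi(a)=\chi(b)=1,\qquad \chi(c)=\chi(d)=-1,\qquad\chi(z)=0.\]
Its restriction to $\langle a,b,c\rangle$ is the map with kernel
$\langle ac,bc\rangle$ used in \cite{EP}. We first need to know that the stable
letters do not distort $\langle a\rangle$.

\begin{lemma}\label{lem:cat0}
The group $G$ is CAT(0), and there is an $\epsilon>0$ such that
$|a^n|\ge\epsilon n$ in $W$ for all $n\ge0$.
\end{lemma}
\begin{proof}
Let $T$ and $T'$ be the Cayley trees of $F(a,b)$ and $F(c,d)$. For
$v\in F(a,b)$ and $w\in F(c,d)$, let $vwz^k$ act on the CAT(0) space
$T\times T'\times\R$ by
\[(p,p',s)\mapsto\bigl(vp,\;wp',\;s+\sqrt{17}\,\chi(vw)+k\bigr).\]
This action of $Q$ is free, proper and cocompact. The translation length of $u_0$
is $\sqrt{1+17}$, and that of each other $u_j$ is $\sqrt{9+9}$. So in the compact
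quotient all five elements are represented by closed geodesics of the same
length. For each $j\ge1$, attach a flat cylinder with its ends on the geodesics
for $u_0$ and $u_j$. Attaching a cylinder along local isometries preserves
non-positive curvature \cite[Proposition II.11.13]{BH}. The resulting compact
space has fundamental group $G$, so $G$ is CAT(0).

An element of infinite order in a CAT(0) group has positive translation length
\cite[Proposition II.6.10]{BH}. Hence $a^n$ moves a base point by at least a
fixed positive multiple of $n$. Each generator of $W$ moves it by a bounded
amount, and the second claim follows.
\end{proof}

For $g\in W$ and $n\ge1$, let $\ell(g,n)$ be the loop at $g$ labelled by
\[(ca)^n(cb)^{-n}(db)^n(da)^{-n}.\]
This loop goes from $g$ to $ga^nb^{-n}$ and back. If $\chi$ is regarded as a
height, then the loop runs around the base of a pyramid with apex $ga^n$. The
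next lemma holds because no filling of the loop in $W$ can avoid the apex.

\begin{lemma}\label{lem:max}
If $f$ is a gauge on $W$, then there is a constant $C$ such that
\[f(ga^n)\le\max_{\ell(g,n)}f+C\qquad\text{for all $g\in W$ and $n\ge1$.}\]
\end{lemma}
\begin{proof}
Present $W$ by the four commutators defining $P$ and the four HNN relations. The
presentation complex is a product of two graphs with four cylinders attached
along $\pi_1$-injective loops. It is therefore a graph of aspherical spaces, and
so is aspherical \cite{SW}. Its universal cover $X$ is a contractible $2$-complex
whose $1$-skeleton is the Cayley graph. In particular, every $1$-cycle in $X$ is
the boundary of exactly one $2$-chain. Let $\Sigma$ be the $2$-chain with
boundary $\ell=\ell(g,n)$. We describe $\Sigma$ in two ways.

For $i\ge0$, put $\alpha_i=a^{-i}$, $\alpha_{-i}=b^{-i}$, $\beta_i=c^i$ and
$\beta_{-i}=d^i$. Since $P$ embeds in $W$, the map
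\[(i,j)\mapsto ga^n\alpha_i\beta_j\]
embeds the square tiling of the plane in $X$. The loop $\ell$ is the image of a
simple staircase loop through $(n,0)$, $(0,n)$, $(-n,0)$ and $(0,-n)$, whose
vertices satisfy $|i|+|j|\in\{n,n+1\}$. So $\Sigma$ is the sum of the suitably
oriented squares inside this staircase. One of these squares has the image $ga^n$
of $(0,0)$ as a corner.

On the other hand, write $\ell$ as a sum of loops of length at most $K$, as in
(G3). Up to translation there are only finitely many such loops. So there is a
constant $D$ such that each of them bounds a $2$-chain all of whose vertices are
within $D$ of every vertex of the loop. By uniqueness, the sum of these
$2$-chains is $\Sigma$, so one of them involves a square with corner $ga^n$.
Hence $ga^n$ is within $D$ of a vertex $h$ with $f(h)\le\max_\ell f+K$. By (G1),
we can take $C=K+KD$.
\end{proof}

\begin{thm}\label{thm:W}
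The group $W$ has no gauge. Consequently, it is not quasi-isometric to any
automatic, CAT(0) or almost convex group.
\end{thm}
\begin{proof}
By Lemmas \ref{lem:qi} and \ref{lem:gauge}, we only need to prove the first
statement. Suppose that $f$ is a gauge with constant $K$, and define
\[M(n)=\sup\bigl\{|f(ga^i)-f(g)|:g\in W,\ |i|\le n\bigr\}.\]
This is finite by (G1). We will show that, for some constant $C'\ge0$,
\begin{equation}\label{eq:rec}
M(3n)\le2M(n)+C'\qquad\text{for all }n\ge1.
\end{equation}

Let $x\in\{a,b\}$ and $y\in\{c,d\}$, so that $(xy)^3=u_j$ for some $j\ge1$. If
$|i|\le3n$, we can write $i=3i'+i''$ with $|i'|\le n$ and $|i''|\le2$. Then
$(xy)^i=t_j^{-1}a^{i'}t_j(xy)^{i''}$, so
\begin{equation}\label{eq:cheap}
|f(h(xy)^i)-f(h)|\le M(n)+6K\qquad\text{for all }h\in W.
\end{equation}
Now let $1\le N\le3n$. Every vertex of $\ell(g,N)$ is within distance $1$ of one
of the elements
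\[g(ac)^i,\quad g(ac)^N(bc)^{-i},\quad g(ad)^N(bd)^{-i},\quad g(ad)^i
\qquad(0\le i\le N).\]
Using \eqref{eq:cheap} at most twice, we see that $f\le f(g)+2M(n)+13K$ on this
loop. Lemma \ref{lem:max} now gives
\[f(ga^N)-f(g)\le2M(n)+13K+C.\]

There is an automorphism $\iota$ of $W$ which inverts $a,b,c,d$ and fixes each
$t_j$. The function $f\circ\iota$ is a gauge with the same constant $K$ and the
same function $M$. Applying the argument to it gives the same bound for
$f(ga^{-N})-f(g)$. As $g$ is arbitrary, these two bounds prove \eqref{eq:rec}.

By induction, \eqref{eq:rec} implies $M(3^k)+C'\le2^k(M(1)+C')$. However, (G2)
and Lemma \ref{lem:cat0} give
\[M(3^k)\ge f(a^{3^k})-f(1)\ge\epsilon3^k/K-K-f(1).\]
These inequalities are incompatible for large $k$.
\end{proof}

\section{The group $G$ is automatic}\label{sec:G}

We use the generating set $A$ of $G$ which consists of the elements $t_j^{\pm1}$,
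the elements $u_i^{\pm1}$, and the elements
\[xz^k\qquad\text{with }x\in\{1,a^{\pm1},b^{\pm1},c^{\pm1},d^{\pm1}\}
\text{ and }|k|\le6.\]
Lengths in $Q$ are measured using $A\cap Q$. Paths which are $K$-close in $Q$ are
then also $K$-close in $G$.

Our first task is to define a projection of $Q$ onto each line
$\langle u_i\rangle$, with positions on the line measured in sixths of $u_i$.
Write $q\in Q$ as $q=vwz^{\zeta(q)}$, where $v$ and $w$ are reduced words in
$F(a,b)$ and $F(c,d)$. The \emph{$x$-coordinate} of $q$ is $v$ if $x\in\{a,b\}$,
and $w$ if $x\in\{c,d\}$. Let $x^{e_x(q)}$ be the longest prefix of the
$x$-coordinate which is a power of $x$, and call $q$ \emph{$x$-axial} if this
prefix is the whole coordinate. Then
\begin{equation}\label{eq:e}
e_x(xq)=e_x(q)+1,\qquad
e_x(qx)-e_x(q)=\begin{cases}1&\text{if $q$ is $x$-axial,}\\0&\text{otherwise.}\end{cases}
\end{equation}
Right multiplication by any of $a,b,c,d,z$ other than $x$ does not change $e_x$.
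Define
\begin{align*}
\rho_0&=5\chi+e_a+\zeta,\\
\rho_i&=e_x+e_y+\zeta\qquad\text{if $i\ge1$ and }u_i=(xy)^3,
\end{align*}
and for $0\le i,j\le4$ put
\[\Delta_{ij}(q)=\rho_i(qu_j)-\rho_i(q).\]
Right multiplication by $a$, $b$, $c$ or $d$ changes $\rho_i$ by at most $6$, and
$\rho_i(qz)=\rho_i(q)+1$. In particular each $\rho_i$ is Lipschitz.

\begin{lemma}\label{lem:rho}
Let $q\in Q$ and $0\le i,j\le4$.
\begin{itemize}
\item[(a)] $\rho_i(u_iq)=\rho_i(q)+6$, and hence
$\Delta_{ij}(u_iq)=\Delta_{ij}(q)$.
\item[(b)] $0\le\Delta_{ij}(q)\le6$, and $\Delta_{ij}(q)$ is determined by $i$,
$j$ and the set of letters $x$ for which $q$ is $x$-axial.
\item[(c)] If $\Delta_{ij}(q)=6$, then $qu_j=u_iq$.
\end{itemize}
\end{lemma}
\begin{proof}
Part (a) follows from the first equation in \eqref{eq:e}. For (b) and (c) we use
the second equation, in four cases.

If $i=j=0$, then $\Delta_{ij}(q)$ is $6$ when $q$ is $a$-axial and $5$ otherwise.
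An $a$-axial element commutes with $u_0=a$.

If $i=0$ and $j\ge1$, then $\chi(u_j)=0$. So the value is $3$ when $u_j$ involves
$a$ and $q$ is $a$-axial, and $0$ otherwise.

If $i\ge1$ and $j=0$, then the value is $1$ when $u_i$ involves $a$ and $q$ is
$a$-axial, and $0$ otherwise.

If $i,j\ge1$, then the value is three times the number of letters $x$ which occur
in both $u_i$ and $u_j$ and for which $q$ is $x$-axial. If there are two such
letters, then $i=j$ and $q$ commutes with $u_i$.
\end{proof}

Next we choose words for elements of $Q$. For any $q\in Q$, let $\omega(q)$ be
the word $vwz^{\zeta(q)}$, spelled in $a,b,c,d,z$ and their inverses. For $q$ in
the set
\[R_i=\{q\in Q:|\rho_i(q)|\le5\}\]
we define a second word $\omega_i(q)$, which follows a level set of $\rho_i$. By
Lemma \ref{lem:rho}(a), the coset $\langle u_i\rangle q$ has a unique element
$\bar q$ with $0\le\rho_i(\bar q)\le5$. We have $q=u_i^{-\delta}\bar q$, where
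$\delta=1$ if $\rho_i(q)<0$ and $\delta=0$ otherwise. Write
$\bar q=vwz^{\zeta(\bar q)}$, and let $x_1\cdots x_N$ be the word $vw$. There are
unique integers $k_1,\ldots,k_N$ such that
\[\rho_i(x_1z^{k_1}\cdots x_lz^{k_l})=0\qquad\text{for }1\le l\le N,\]
and they satisfy $|k_l|\le6$. With brackets marking single letters of $A$, we
define
\[\omega_i(q)=[u_i^{-\delta}]\,[x_1z^{k_1}]\cdots[x_Nz^{k_N}]\,[z^{\rho_i(\bar q)}].\]
An element of $Q$ is determined by its image in $P$ and its value under $\rho_i$,
so this word represents $q$.

\begin{lemma}\label{lem:blocks}
The words $\omega(q)$ and $\omega_i(q)$ have the following properties.
\begin{itemize}
\item[(a)] The length of $\omega_i(q)$ depends only on $i$ and the coset
$\langle u_i\rangle q$.
\item[(b)] The language $\omega(Q)$ is regular. For fixed $i$ and $j$, so is the
set of words $\omega_i(q)$ for which $\rho_i(q)$ and $\Delta_{ij}(q)$ take
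prescribed values.
\item[(c)] For each $D$ there is a $K$ such that the following holds whenever
$h\in Q$ has length at most $D$ and $|m|\le D$. The paths from $1$ labelled
$\omega(q)$ and $\omega(qh)$ are $K$-close. If $q$ and $q'=u_i^{-m}qh$ both lie
in $R_i$, then the path from $1$ labelled $\omega_i(q)$ and the path from $u_i^m$
labelled $\omega_i(q')$ are $K$-close.
\end{itemize}
\end{lemma}
\begin{proof}
Part (a) holds because the length $N+2$ is determined by $\bar q$.

In (b), the first statement is clear. For the second, the value of $\rho_i(q)$
fixes the first and last letters, and $x_1\cdots x_N$ may be any reduced word in
$F(a,b)$ followed by any reduced word in $F(c,d)$. A finite automaton can check
this form while recording the letters $x$ for which $x_1\cdots x_l$ is $x$-axial.
By \eqref{eq:e}, this record and $x_{l+1}$ determine $k_{l+1}$. By Lemma
\ref{lem:rho}, the final record determines
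$\Delta_{ij}(\bar q)=\Delta_{ij}(q)$.

In (c), all bounds will depend only on $D$. Two geodesics in a tree with nearby
initial points and nearby final points are close. By $(*)$, the same is true of
paths in a product of two or three trees which follow a geodesic in each factor
in turn. This proves the statement about $\omega$.

For $\omega_i$, remove the first and last edges of the two paths. The remaining
paths have nearby initial points and nearby final points. Their projections to
$P$ are of the type just described, so these projections are close. By Lemma
\ref{lem:rho}(a), the function $\rho_i$ is constant on each of the two paths,
with values $-6\delta$ and $6(m-\delta')$ for some $\delta,\delta'\in\{0,1\}$.
Since $\rho_i-\zeta$ is a Lipschitz function of the projection to $P$, the values
of $\zeta$ at corresponding vertices differ by a bounded amount. So the paths are
close in $Q$, and they remain so when the removed edges are restored.
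\end{proof}

We now recall the normal form theorem for HNN extensions
\cite[Chapter IV.2]{LS}. For $1\le j\le4$, put
\[\lambda(t_j)=\mu(t_j^{-1})=0\qquad\text{and}\qquad\mu(t_j)=\lambda(t_j^{-1})=j,\]
so that $u_{\lambda(\tau)}\tau=\tau u_{\mu(\tau)}$ for each stable letter
$\tau=t_j^{\pm1}$. Consider an expression
\begin{equation}\label{eq:expr}
g=q_0\tau_1q_1\cdots\tau_nq_n,
\end{equation}
where each $q_l\in Q$ and each $\tau_l$ is a stable letter, and write
$\lambda_l=\lambda(\tau_l)$ and $\mu_l=\mu(\tau_l)$. The expression is
\emph{reduced} if there is no $1\le l<n$ with $\tau_{l+1}=\tau_l^{-1}$ and
$q_l\in\langle u_{\mu_l}\rangle$. Every $g\in G$ has a reduced expression. By
Britton's Lemma, the reduced expressions for $g$ are exactly those obtained from
a given one by keeping the stable letters and making the replacements
\begin{equation}\label{eq:slide}
q_l\longmapsto u_{\mu_l}^{-m_l}\,q_l\,u_{\lambda_{l+1}}^{m_{l+1}},
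\end{equation}
for some integers $m_1,\ldots,m_n$. Here the left factor is omitted when $l=0$,
and the right factor is omitted when $l=n$.

\begin{defn}
A reduced expression \eqref{eq:expr} is \emph{normal} if $n=0$, or if there are
$r_1,\ldots,r_n\in\{0,\ldots,5\}$ such that $r_n=\rho_{\mu_n}(q_n)$ and
\begin{equation}\label{eq:normal}
r_l=\rho_{\mu_l}(q_l)+\min\bigl(r_{l+1},\Delta_{\mu_l\lambda_{l+1}}(q_l)\bigr)
\qquad\text{for }1\le l<n.
\end{equation}
These equations imply that $q_l\in R_{\mu_l}$ for $l\ge1$, so we can form the
word
\[\omega(q_0)\,\tau_1\,\omega_{\mu_1}(q_1)\cdots\tau_n\,\omega_{\mu_n}(q_n).\]
Let $L$ be the set of words obtained in this way from normal expressions.
\end{defn}

\begin{lemma}\label{lem:normal}
Every element of $G$ has exactly one normal expression, and the language $L$ is
regular.
\end{lemma}
\begin{proof}
Fix a reduced expression \eqref{eq:expr}. We may assume that $n\ge1$. For
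$1\le l<n$, put $i=\mu_l$ and $j=\lambda_{l+1}$, and define $\Phi_l:\Z\to\Z$ by
\begin{equation}\label{eq:Phi}
\Phi_l(6m+r)=\rho_i(q_lu_j^m)+\min\bigl(r,\Delta_{ij}(q_lu_j^m)\bigr)
\qquad(m\in\Z,\ 0\le r\le5).
\end{equation}
A choice of $m_l\in\Z$ and $r_l\in\{0,\ldots,5\}$ is the same as a choice of one
integer $s_l=6m_l+r_l$. By Lemma \ref{lem:rho}(a), the expression given by
\eqref{eq:slide} is normal, with these $r_l$, if and only if
\[s_n=\rho_{\mu_n}(q_n)\qquad\text{and}\qquad s_l=\Phi_l(s_{l+1})
\quad\text{for }1\le l<n.\]
These equations have exactly one solution, which proves the first claim.

For the second, form a finite directed graph with an initial vertex, a final
vertex, and a vertex $(\tau,r)$ for each stable letter $\tau$ and each
$0\le r\le5$. Label its edges by languages as follows, where $i=\mu(\tau)$ and
$j=\lambda(\tau')$.
\begin{itemize}
\item From the initial vertex to the final vertex: $\omega(Q)$.
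\item From the initial vertex to $(\tau,r)$: $\omega(Q)\tau$.
\item From $(\tau,r)$ to $(\tau',r')$: the words $\omega_i(q)\tau'$ with
$r=\rho_i(q)+\min(r',\Delta_{ij}(q))$, excluding $q=1$ if $\tau'=\tau^{-1}$.
\item From $(\tau,r)$ to the final vertex: the words $\omega_i(q)$ with
$\rho_i(q)=r$.
\end{itemize}
Each label is regular by Lemma \ref{lem:blocks}(b). Since
$R_i\cap\langle u_i\rangle=\{1\}$, the exclusion of $q=1$ says precisely that the
expression is reduced. So $L$ is the set of words read along paths from the
initial vertex to the final vertex, and is therefore regular.
\end{proof}

A small change to $q_n$ can alter all of the integers $s_l$. For the paths to
stay synchronised, the resulting changes in length must not accumulate. This is
the purpose of the minimum in \eqref{eq:normal}, as the next lemma shows.

Fix a reduced expression \eqref{eq:expr} with $n\ge1$. Given any $s\in\Z$, put
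$s_n=s$, $s_l=\Phi_l(s_{l+1})$ and $m_l=\lfloor s_l/6\rfloor$. For $0\le l<n$, let
$q_l(s)$ be the element on the right of \eqref{eq:slide}. By \eqref{eq:Phi} and
Lemma \ref{lem:rho}, we have $q_l(s)\in R_{\mu_l}$ for $1\le l<n$. Let
$\Omega(s)$ be the path from $1$ labelled
\[\omega(q_0(s))\,\tau_1\,\omega_{\mu_1}(q_1(s))\cdots
\omega_{\mu_{n-1}}(q_{n-1}(s))\,\tau_n.\]
We call the subpath which spells $q_l(s)$ its \emph{$l$th block}. Just after the
letter $\tau_l$, the path is at the vertex
\begin{equation}\label{eq:vertex}
q_0\tau_1\cdots q_{l-1}\tau_l\,u_{\mu_l}^{m_l}.
\end{equation}

\begin{lemma}\label{lem:carry}
There is a constant $K$, independent of $s$ and of the reduced expression, such
that $\Omega(s)$ and $\Omega(s+1)$ are $K$-close.
\end{lemma}
\begin{proof}
Use the notation of \eqref{eq:Phi}, and put $\Delta=\Delta_{ij}(q_lu_j^m)$. Then
\[\Phi_l(6m+r+1)-\Phi_l(6m+r)=
\begin{cases}
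\min(r+1,\Delta)-\min(r,\Delta)&\text{if }r\le4,\\
\Delta-\min(5,\Delta)&\text{if }r=5.
\end{cases}\]
As $0\le\Delta\le6$, this difference is always $0$ or $1$. When $r=5$, it equals
$1$ only if $\Delta=6$.

Let $s_l,m_l$ be the integers associated with $s$, and let $s'_l,m'_l$ be those
associated with $s+1$. By the previous paragraph, there is an index $0\le p<n$
such that
\[s'_l=s_l\quad\text{for }1\le l\le p,\qquad s'_l=s_l+1\quad\text{for }p<l\le n.\]
In particular, $m'_l-m_l\in\{0,1\}$ for all $l$. By \eqref{eq:vertex} and Lemma
\ref{lem:blocks}(c), corresponding blocks of the two paths are $K_1$-close, for an
absolute constant $K_1\ge1$. Corresponding edges labelled $\tau_l$ are $1$-close.

We claim that the $l$th blocks have equal lengths whenever $l\ne p$. If $l<p$,
they are identical. Suppose that $p<l<n$, and put $i=\mu_l$, $j=\lambda_{l+1}$
and $m=m_{l+1}$. By Lemma \ref{lem:blocks}(a), it is enough to show that
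\[\langle u_i\rangle q_lu_j^{m'_{l+1}}=\langle u_i\rangle q_lu_j^{m}.\]
This is clear if $m'_{l+1}=m$. Otherwise $m'_{l+1}=m+1$ and $s_{l+1}=6m+5$. Since
$l>p$, we have $\Phi_l(s_{l+1}+1)=\Phi_l(s_{l+1})+1$, and so
$\Delta_{ij}(q_lu_j^m)=6$. Lemma \ref{lem:rho}(c) now gives
$q_lu_j^{m+1}=u_iq_lu_j^m$, which proves the claim.

Thus at most one pair of blocks differs in length, and that pair differs by at
most $K_1$. By $(*)$, the two paths are $2K_1$-close.
\end{proof}

We can now complete the proof of the main result.

\begin{thm}
The group $G$ is automatic and CAT(0). Its retract $W$ is not quasi-isometric to
any automatic, CAT(0) or almost convex group. In particular, a retract of an
automatic group need not be automatic.
\end{thm}
\begin{proof}
By Lemma \ref{lem:cat0} and Theorem \ref{thm:W}, it remains to show that $G$ is
automatic. By Lemma \ref{lem:normal}, the language $L$ is regular and contains
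exactly one word $\nu(g)$ for each $g\in G$. We show that the paths from $1$
labelled $\nu(g)$ and $\nu(gh)$ are uniformly close for $h\in A$. Let
\eqref{eq:expr} be the normal expression for $g$.

Suppose first that $h\in A\cap Q$. If $n=0$, then Lemma \ref{lem:blocks}(c)
applies directly. If $n\ge1$, then replacing $q_n$ by $q_nh$ gives a reduced
expression for $gh$, with the same maps $\Phi_l$ and the same paths $\Omega(s)$.
Put $i=\mu_n$ and
\[s=\rho_i(q_n),\quad s'=\rho_i(q_nh),\quad m=\lfloor s/6\rfloor,\quad
m'=\lfloor s'/6\rfloor.\]
By the proof of Lemma \ref{lem:normal}, the path for $\nu(g)$ is $\Omega(s)$
followed by a path labelled $\omega_i(u_i^{-m}q_n)$, and the path for $\nu(gh)$
is $\Omega(s')$ followed by a path labelled $\omega_i(u_i^{-m'}q_nh)$. Since
$\rho_i$ is Lipschitz, $|s-s'|$ and $|m-m'|$ are uniformly bounded. A bounded
number of applications of Lemma \ref{lem:carry} shows that $\Omega(s)$ and
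$\Omega(s')$ are uniformly close. The two final pieces are uniformly close by
\eqref{eq:vertex} and Lemma \ref{lem:blocks}(c). By $(*)$, so are the whole
paths.

Now suppose that $h=\tau$ is a stable letter. After replacing $(g,\tau)$ by
$(g\tau,\tau^{-1})$ if necessary, we may assume that the expression
\[g\tau=q_0\tau_1q_1\cdots\tau_nq_n\,\tau\,1\]
is reduced. This expression is normal: keep $r_1,\ldots,r_n$ and take
$r_{n+1}=\rho_{\mu(\tau)}(1)=0$, so that the minimum in the new instance of
\eqref{eq:normal} vanishes. Hence
\[\nu(g\tau)=\nu(g)\,\tau\,\omega_{\mu(\tau)}(1).\]
The word $\omega_{\mu(\tau)}(1)$ has length $2$, so the two paths are $3$-close.
Therefore $L$ is an automatic structure for $G$.
\end{proof}

\end{document}
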